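\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\G{\mathbb G}
\newcommand{\PP}{\mathcal P}\newcommand{\LL}{\mathcal L}\newcommand{\Al}{\mathbf A}
\newcommand{\ta}{\tilde\alpha}\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Brownian motion in an alcove]{Pitman and L\'evy transforms and Brownian motion in an alcove of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pitman's theorem builds a Brownian motion conditioned to stay positive from a free one. Bougerol and Defosseux did the same for an interval, with infinitely many Pitman transforms and a final L\'evy transform, and asked what happens in higher rank. We prove such a representation for the alcove of every irreducible affine Weyl group. The convergence is almost sure and locally uniform, and it holds along all reduced words at once. The L\'evy correction can never be omitted. For the eigenvalues of the Brownian motion on $SU(n)$, it can be replaced by the mean of $n$ consecutive Pitman iterates.
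\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf 1.1.} If $B$ is a real Brownian motion, then $B_t-2\inf_{s\le t}B_s$ is a Brownian motion conditioned to stay positive (Pitman \cite{pit}). Biane, Bougerol and O'Connell \cite{bbo,bbo2} replaced the half-line by the chamber of a finite Coxeter group. They apply one Pitman transform for each letter of the longest element. An affine Weyl group has no longest element. For the simplest one, whose alcove is an interval, Bougerol and Defosseux \cite{bd} showed that the iterated Pitman transforms diverge, but that they converge when the last one is changed into a L\'evy transform. After a time inversion, the limit is the Brownian motion conditioned to stay in the interval. Their proof uses a dihedral approximation which is special to rank one, and they left open the case $A_n^{(1)}$, $n\ge2$. We settle this case together with all the other types.

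\medskip
\noindent{\bf 1.2.} Let $R$ be an irreducible reduced crystallographic root system in a Euclidean space $E$ of dimension $r$. Let $\alpha_1,\dots,\alpha_r$ be its simple roots and $\theta$ its highest root, normalized by $|\theta|^2=2$. We write $\alpha^\vee=2\alpha/|\alpha|^2$. The alcove is
$$\Al=\{x\in E;\ \langle\theta,x\rangle<1,\ \langle\alpha_i,x\rangle>0\text{ for }1\le i\le r\}.$$
The reflections $s_0,\dots,s_r$ in its walls generate the affine Weyl group $W$, with length $\ell$ and Bruhat order $\le$. On the space-time $V=\R\times E$ we let
$$\ta_0(t,x)=t-\langle\theta,x\rangle,\qquad \ta_i(t,x)=\langle\alpha_i^\vee,x\rangle\quad(1\le i\le r).$$
These are linear coordinates on $V$. They are all positive exactly on the cone $C=\{(t,tx);\ t>0,\ x\in\Al\}$. We identify $E$ with $\{0\}\times E$ and put $\alpha_0=-\theta$. The Pitman and L\'evy transforms of a continuous path $\eta$ in $V$ with $\eta(0)=0$ are
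$$\PP_i\eta(t)=\eta(t)-\inf_{s\le t}\ta_i(\eta(s))\,\alpha_i,\qquad
\LL_i\eta(t)=\eta(t)-\frac12\inf_{s\le t}\ta_i(\eta(s))\,\alpha_i .$$
For a word $\bi=(i_1,\dots,i_n)$ let $\PP_\bi=\PP_{i_n}\cdots\PP_{i_1}$. When $w=s_{i_n}\cdots s_{i_1}$ is reduced, $\PP_\bi$ depends only on $w$ (see \cite{bbo}) and is denoted by $\PP_w$. We say that a word \emph{has $N$ sweeps} if it can be cut into $N$ blocks, each containing all the letters $0,\dots,r$.

Our main result is the following (Theorem \ref{main} and Proposition \ref{diverge}).

\begin{theo*}
Let $\mu\in\bar\Al$ and $B^{(\mu)}(t)=(t,B_t+t\mu)$, where $B$ is a standard Brownian motion in $E$. There is a continuous process $\Lambda(t)=(t,tZ_{1/t})$, adapted to $B$, such that $Z$ is a Brownian motion started from $\mu$ and conditioned to stay in $\Al$ forever, and such that the following holds.

(i) Almost surely, for $0\le i\le r$, uniformly for $t$ in compact subsets of $[0,\infty)$,
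$$\lim_{\ell(w)\to\infty,\ s_iw>w}\ta_i\big(\LL_i\PP_wB^{(\mu)}(t)\big)=\ta_i(\Lambda(t)).$$

(ii) Almost surely, for all $0<s<T$ there is an $N$ such that $\PP_\bi B^{(\mu)}-\Lambda$ is constant on $[s,T]$ for every word $\bi$, reduced or not, which has $N$ sweeps.

(iii) For each infinite reduced word $(i_k)$, almost surely, $\PP_{i_k}\cdots\PP_{i_1}B^{(\mu)}(t)$ diverges for every $t>0$.
\end{theo*}

Thus the L\'evy transform at the $i$-th wall gives the $i$-th coordinate of the conditioned process. When $r=1$, one coordinate and the time determine the point, and (i) for fixed $t$ is the theorem of \cite{bd}, up to a change of scale.

In type $A_{n-1}^{(1)}$, $Z$ describes the eigenvalues of the Brownian motion on $SU(n)$, or $n$ non colliding Brownian motions on a circle seen from their center of mass \cite{hw}. Reading the indices modulo $n$, we obtain (Theorem \ref{typeA})
$$\Lambda(t)=\lim_{k\to\infty}\frac1n\sum_{l=1}^{n}\PP_{k+l}\cdots\PP_2\PP_1B^{(\mu)}(t).$$
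For $n=2$ this mean is the L\'evy transform.

\medskip
\noindent{\bf 1.3.} The proof has two parts. In the first one we approximate $B^{(\mu)}$ by a random Littelmann path. Finitely many Pitman transforms make this path dominant, and the law of the result is explicit. The difficulty is that their number is unbounded along the approximation. We show that, with high probability, only a bounded number of sweeps affect the increments after a given positive time. The relevant quantity is the function $\varepsilon_i^*$ on the crystal $B(\infty)$, evaluated after these sweeps. Kashiwara's involution preserves the Boltzmann measure on $B(\infty)$, and it allows us to compare this quantity with the oscillation of a random path near time $0$, which is small. This gives (ii).

The second part is deterministic. We show that, when $s_iw>w$, $\ta_i(\LL_i\PP_w\eta(t))$ is bounded by a multiple of the oscillation of $\eta$ on $[0,t]$, \emph{uniformly in $w$}. Used for small $t$, this turns (ii) into (i).

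\medskip
\noindent{\bf 1.4.} Section \ref{cond} defines the conditioned processes. Section \ref{cryst} contains the results on crystals, and Section \ref{approx} the approximation. The process $\Lambda$ is constructed in Section \ref{hwp}. The uniform bound is proved in Section \ref{bound}, and the representation theorems in Section \ref{rep}.

\medskip
\noindent{\bf 1.5.} Several ingredients come from earlier work. The time inversion, the L\'evy correction and the harmonic series argument at the end of Lemma \ref{finite} are in \cite{bd}. Random Littelmann paths were introduced by Lecouvey, Lesigne and Peign\'e \cite{llp}. The plan of using them for our problem is due to Defosseux \cite{def2}, which is the closest work in higher rank. She proves in type $A$ the convergences of our Proposition \ref{conv}, the second one for finite dimensional distributions (see also \cite{def1}). She leaves open the exchange of limits, and proposes a conjectural correction under several assumptions. The first of them is (\ref{assump}) below. Defosseux and Herent \cite{dh} use the same approximation to prove a converse of the theorem of \cite{bd} in rank one.

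On the algebraic side we rely on Littelmann \cite{lit}, Kashiwara \cite{k93,k95,k96}, Kashiwara and Saito \cite{ks}, and on the tilting theory of Buan, Iyama, Reiten and Scott \cite{birs}. The convex function of Section \ref{bound} is modelled on the support function of an affine Mirkovi\'c--Vilonen polytope \cite{bkt}.

\medskip
\noindent{\bf 1.6.} In rank one, \cite{bd} also shows that the size of the correction tends to an explicit constant. In higher rank we prove that it does not tend to $0$, but we do not determine whether it has a limit. The representation theorem does not need this.

\medskip
\noindent{\bf 1.7.} Until Section \ref{rep}, $\mu$ lies in the open alcove $\Al$. We denote by $L$ the largest length of an element of a proper standard parabolic subgroup of $W$. These subgroups are finite. A reduced word of length at least $N(L+1)$ has $N$ sweeps.

\section{Conditioned Brownian motions}\label{cond}

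\subsection{The conditioned Brownian motion in the alcove}
The facts of this section are classical, see Frenkel \cite{fre} and \cite{def2}. Let $p_t$ be the heat kernel of $E$. The Brownian motion killed on $\partial\Al$ has the kernel $u_t(x,y)=\sum_{w\in W}\det(w)p_t(wx,y)$. Its ground state is $D(x)=c\prod_{\alpha>0}\sin\pi\langle\alpha,x\rangle$, where $c$ makes $\varpi(dx)=D(x)^2dx$ a probability on $\Al$.

The closed alcove is the set of conjugacy classes of the simply connected compact group with root system $R$. The irreducible characters $\chi_\nu$ are orthonormal in $L^2(\varpi)$ and span a dense subspace of the continuous functions on $\bar\Al$. If $\rho$ is the half sum of the positive roots, then
\begin{align}\label{heat}
u_t(x,y)&=e^{-2\pi^2|\rho|^2t}D(x)D(y)k_t(x,y),\\
k_t(x,y)&=\sum_\nu e^{-2\pi^2(|\nu+\rho|^2-|\rho|^2)t}\chi_\nu(x)\overline{\chi_\nu(y)}.\nonumber
\end{align}
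The function $k_t$ is an average of the heat kernel of the group. It is continuous and positive on $\bar\Al^2$, and tends uniformly to $1$ as $t\to\infty$.

The conditioned Brownian motion $Z^x$, $x\in\bar\Al$, is the diffusion started from $x$ with transitions $k_t(x,y)\varpi(dy)$. It lies in $\Al$ at all positive times.

\subsection{The conditioned space-time Brownian motion in the cone}
Let $\hat V=\R\Lambda_0\oplus E\oplus\R\delta$ be the weight space of the untwisted affine Lie algebra of $R$ (see Kac \cite{kac}). Its invariant form $(\cdot|\cdot)$ extends the scalar product of $E$. The vectors $\Lambda_0,\delta$ are isotropic and orthogonal to $E$, and $(\Lambda_0|\delta)=1$. The \emph{level} of $v$ is $(\delta|v)$.

We identify $V$ with $\hat V/\R\delta$. In $\hat V$ one has $\alpha_0=\delta-\theta$, and $\PP_i,\LL_i$ are defined by the same formulas. We write $v\ge0$ when $v\in\sum_i\R_+\alpha_i$. Let $\Lambda_i$ be the fundamental weights and $\hat\rho=g\Lambda_0+\rho$ their sum, where $g$ is the dual Coxeter number. For $y\in E$ let
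$$\hat y=\Lambda_0+y-\tfrac12|y|^2\delta .$$
Then $w\hat y=\widehat{wy}$ for $w\in W$, and $0<(\hat y|\alpha_i)<1$ when $y\in\Al$.

For $v=(t,ty)\in\bar C$ with $t>0$, let
\begin{equation}\label{defh}
h_\mu(v)=\sum_{w\in W}\det(w)e^{(\hat\mu|wv-v)}=\frac{u_{1/t}(\mu,y)}{p_{1/t}(\mu,y)},
\end{equation}
and let $h_\mu=0$ outside $\bar C$. This is the probability that the Brownian bridge of duration $1/t$ from $\mu$ to $y$ stays in $\Al$. By time inversion it is also the probability that $v+B^{(\mu)}$ stays in $C$ forever.

We put $A(t)=(t,tZ^\mu_{1/t})$ and $A(0)=0$. Given $Z^\mu_{1/s}$, the path of $Z^\mu$ on $[0,1/s]$ is a bridge conditioned to stay in $\Al$. So, given $A(s)=v$, the process $A(s+\cdot)$ is $v+B^{(\mu)}$ conditioned to stay in $C$ forever. Moreover, almost surely,
\begin{equation}\label{inside}
\min_i\inf_{t\ge s}\ta_i(A(t))>0\quad\text{for all }s>0,\qquad \lim_{T\to\infty}h_\mu(A(T))=1 .
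\end{equation}

\section{Crystals and string parameters}\label{cryst}

\subsection{Littelmann paths and the crystal $B(\infty)$}
Let $\pi_\lambda$ be the segment from $0$ to $\lambda$. A path is dominant if all the $\ta_i$ are non negative on it. Under the root operators $e_i,f_i$, a dominant rational piecewise linear path with integral endpoint $\lambda$ generates a crystal isomorphic to $B(\lambda)$, see \cite{lit,k96}. We call its elements \emph{Littelmann paths} of highest weight $\lambda$. For such a path $\eta$, $\wt\eta$ is the endpoint, and
$$\varepsilon_i(\eta)=-\min\ta_i(\eta),\qquad \varphi_i(\eta)=\varepsilon_i(\eta)+\ta_i(\wt\eta),\qquad e_i^{\max}\eta=\PP_i\eta .$$
A concatenation $\eta*\zeta$ of Littelmann paths is a Littelmann path, and it obeys the tensor product rule. That is, $e_i$ acts on $\eta$ if $\varphi_i(\eta)\ge\varepsilon_i(\zeta)$ and on $\zeta$ otherwise, and $\varepsilon_i(\eta*\zeta)=\max(\varepsilon_i(\eta),\varepsilon_i(\zeta)-\ta_i(\wt\eta))$.

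The crystal $B(\infty)$, with highest element $1$, has a weight preserving involution $b\mapsto b^*$. Conjugation by it defines $e_i^*,f_i^*,\varepsilon_i^*$. We use three results of Kashiwara \cite{k93}, \cite[\S8]{k95}.

\smallskip
(K1) There is an embedding $B(\lambda)\to B(\infty)$ which commutes with the $e_i$ and shifts weights by $-\lambda$. Its image, again denoted by $B(\lambda)$, is $\{b;\ \varepsilon_i^*(b)\le\ta_i(\lambda)\text{ for all }i\}$. We write $b(\eta)$ for the image of a Littelmann path $\eta$.

(K2) Let $B_i=\{b_i(n);\ n\in\Z\}$ be the elementary crystal: $\wt b_i(n)=n\alpha_i$, $\varphi_i=-\varepsilon_i=n$, and $\varepsilon_j=-\infty$ for $j\ne i$. The map $b\mapsto e_i^{*p}b\otimes b_i(-p)$, where $p=\varepsilon_i^*(b)$, is a strict embedding of $B(\infty)$ in $B(\infty)\otimes B_i$.

(K3) The involution exchanges the Demazure crystals $B_w(\infty)$ and $B_{w^{-1}}(\infty)$. So an element obtained from $1$ by $N$ powers of the $f_j$ is also obtained from $1$ by $N$ powers of the $f_j^*$.

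\smallskip
By (K2), $\varphi_i(b)\ge-\varepsilon_i^*(b)$ in $B(\infty)$. For a Littelmann path $\eta$ of highest weight $\lambda$ this reads
\begin{equation}\label{slack}
\varphi_i(\eta)\ge\ta_i(\lambda)-\varepsilon_i^*(b(\eta)).
\end{equation}

\subsection{Two lemmas on concatenation}

\begin{lemm}\label{concat}
Let $\eta,\zeta$ be Littelmann paths. If $\PP_\bi\zeta$ is dominant for a word $\bi$ of length $N$, then $b(\eta*\zeta)=f_{j_1}^{*a_1}\cdots f_{j_N}^{*a_N}b(\eta)$ for some letters $j_k$ and integers $a_k\ge0$.
\end{lemm}

\begin{proof}
An element of $B(\infty)$ is determined by the values of the $\varepsilon_j$ on its images under all products of the $e_j$. By the tensor product rule, $b(\eta*\zeta)$ therefore depends on $\zeta$ only through $b(\zeta)$.

Let $d_{i,n}=f_i^n\pi_{n\Lambda_i}$. We claim that, for a Littelmann path $c$ of highest weight $\nu$,
\begin{equation}\label{append}
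b(c*d_{i,n})=f_i^{*a}b(c),\quad\text{where } a=(n+p-\ta_i(\nu))^+,\quad p=\varepsilon_i^*(b(c)).
\end{equation}
Write $b(c)=b_0\otimes b_i(-p)$ as in (K2). Let $x=b_i(-p)\otimes t_\nu\otimes d_{i,n}$, where $t_\nu$ only shifts the weight by $\nu$, so that $c*d_{i,n}$ corresponds to $b_0\otimes x$. For $j\ne i$, $\varepsilon_j$ vanishes on the $i$-string of $d_{i,n}$. So, at each stage of a raising of $c*d_{i,n}$, $e_j$ acts on the factor $b_0$ and $\varepsilon_j$ is read on that factor. As for $e_i$ and $\varepsilon_i$, they depend on $x$ only through
$$\varepsilon_i(x)=\max(p,\ n+2p-\ta_i(\nu))=p+a,$$
which drops by one each time $e_i$ acts on $x$. The same description holds for $b_0\otimes b_i(-p-a)$. This proves (\ref{append}).

Since $p\le\ta_i(\nu)$, every $a\ge0$ occurs in (\ref{append}) for some $n$. By (K3) there is thus a concatenation $\zeta'$ of $N$ paths of the form $d_{i,n}$ with $b(\zeta')=b(\zeta)$. We conclude by applying (\ref{append}) $N$ times to $\eta*\zeta'$.
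\end{proof}

\begin{lemm}\label{finite}
Let $\kappa,T>0$ and $p\in\N$. There is an $N$ with the following property. Let $m>0$ satisfy $\kappa m\in2\N$. Let $\zeta_1,\dots,\zeta_p$ be Littelmann paths of total level at most $mT$, with $\varepsilon_i(\zeta_l)\le\kappa m/2$ for all $i,l$. Then $\pi_{\kappa m\hat\rho}*\zeta_1*\cdots*\zeta_p$ can be made dominant by $N$ Pitman transforms.
\end{lemm}

\begin{proof}
We use induction on $p$, the case $p=0$ being clear. Suppose that $N'$ transforms suffice for $c=\pi_{\kappa m\hat\rho}*\zeta_1*\cdots*\zeta_{p-1}$. The highest weight $\lambda$ of $c$ has level between $\kappa gm$ and $(\kappa g+T)m$. Only the crystal structure matters, so we may replace $c$ by the corresponding path in the crystal of $\pi_\lambda$. It is obtained from $\pi_\lambda$ by $N'$ powers of the $f_i$.

We next replace $\zeta_p$ by a segment. Let $q=\kappa m\hat\rho/2$, and let $\zeta'$ be $\zeta_p$ followed by the segment which joins its endpoint to $-q$. Every $\ta_i(\zeta')$ is minimal at the endpoint, so the reversed path of $\zeta'$ is dominant and ends at $q$. Reversal exchanges $e_i$ and $f_i$. Hence the crystals generated by $\zeta'$ and $\pi_{-q}$ are isomorphic, with $\zeta'$ corresponding to $\pi_{-q}$. Their paths have integral minima, so the tensor product rule applies. A word which makes $c*\pi_{-q}$ dominant thus does the same for $c*\zeta'$, and for its initial part $c*\zeta_p$.

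Consider $\psi=(c*\pi_{-q})/m$ in $V$, the two pieces being run on $[0,1]$ and $[1,2]$. Its level on $[1,2]$ is at least that of $\kappa\hat\rho/2$. A transform $\PP_i$, or a power of $f_i$, replaces each velocity $v$ by $v$ or $s_iv$. This increases the norm of the $E$-component of $v$ by at most $\sqrt2\,|(\delta|v)|$. So after $n$ transforms the speed of $\psi$ is at most $K(n+1)$, where $K$ depends only on $R,\kappa,T,N'$.

After $N'$ transforms the path is dominant on $[0,1]$. Suppose that after $n$ transforms it is dominant on $[0,t]$, where $1\le t<2$. At time $t$ some $\ta_j$ is at least $\kappa/2$. Apply $\PP_w$, where $w$ is the longest element of the finite group generated by the $s_i$, $i\ne j$. This uses at most $L$ transforms and does not change the path on $[0,t]$. By \cite{bbo}, it makes the $\ta_i$, $i\neq j$, non negative at all times. By the bound on the speed, the new path is dominant up to time $\min(2,t+K'/(n+L+1))$, where $K'>0$ depends only on $R,\kappa,K$. The harmonic series diverges, so time $2$ is reached in a bounded number of steps.
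\end{proof}

\subsection{Inequalities for the string parameters}
We write $e_\bi^{\max}=e_{i_n}^{\max}\cdots e_{i_1}^{\max}$, and $e_w^{\max}$ when $\bi$ is a reduced word of $w$. Subwords need not be consecutive.

\begin{prop}\label{ineq}
Let $b\in B(\infty)$ and $\epsilon=\max_i\varepsilon_i(b)$.

(a) If $\bj$ is a subword of $\bi$, then $\varepsilon_l^*(e_\bi^{\max}b)\le\varepsilon_l^*(e_\bj^{\max}b)$ for all $l$.

(b) Let $w\le w'$ and $\Delta=\wt e^{\max}_{w'}b-\wt e^{\max}_wb$. Then $0\le\Delta\le\epsilon(w\hat\rho-w'\hat\rho)$. Moreover $v^{-1}\Delta\ge0$ whenever $w=vu$ with $\ell(w)=\ell(v)+\ell(u)$.

(c) If $e_jb\ne0$, then $\wt e^{\max}_we_jb\ge\wt e^{\max}_wb$ for all $w$.
\end{prop}

The last inequality in (b) extends the condition $x_k/k\ge x_{k+1}/(k+1)$ satisfied by the string parameters of $A_1^{(1)}$.

\begin{proof}
Suppose first that the Cartan matrix is symmetric. Let $\Pi$ be the completed preprojective algebra. Let $S_i$ be its simple modules, $P_i$ their projective covers, and $I_i$ the annihilator of $S_i$. Dimension vectors, written $\dim$, are taken in $\sum\N\alpha_i$. Put $I_\bi=I_{i_n}\cdots I_{i_1}$. We recall two groups of facts.

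By \cite[\S5]{ks}, the irreducible components $Z_b$ of the varieties of finite dimensional $\Pi$-modules are indexed by $B(\infty)$. A general $M\in Z_b$ has $\dim M=-\wt b$, and $S_i$ has multiplicity $\varepsilon_i(b)$ in its head and $\varepsilon_i^*(b)$ in its socle. The module $I_iM$ is then general in $Z_{e_i^{\max}b}$. Conversely, $Z_b$ contains every module $M$ with $\dim M=-\wt b$ and $I_iM\in Z_{e_i^{\max}b}$.

By \cite{birs} (see also \cite[\S5]{bkt}), for a reduced word of $w$ the ideal $I_\bi=I_w$ depends only on $w$, and $I_{s_iw}\ne I_w$. It is a tilting module of projective dimension at most one. If a finite dimensional module $X$ is a quotient of a sum of copies of $I_w$, then
\begin{equation}\label{tilt}
w^{-1}\dim X=\dim\Hom_\Pi(I_w,X)\ge0 .
\end{equation}
When $s_iw>w$ this applies to $X=S_i$, and shows that $S_i$ occurs $\ta_i(w\Lambda_j)$ times in the head of $I_wP_j$. By induction, $\dim P_j/I_wP_j=\Lambda_j-w\Lambda_j$.

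Now let $M$ be general in $Z_b$. The inclusion $I_\bi M\subset I_\bj M$ gives an inclusion of socles, which is (a). In (b), $I_{w'}\subset I_w$ by the subword property, and $\Delta=\dim X$ with $X=I_wM/I_{w'}M$. Since $M$ is a quotient of $P=\bigoplus_jP_j^{\oplus\epsilon}$, $X$ is a quotient of $I_wP/I_{w'}P$, whose dimension is $\epsilon(w\hat\rho-w'\hat\rho)$. Also $X$ is a quotient of $I_v(I_uM)$, hence of a sum of copies of $I_v$, and (\ref{tilt}) gives $v^{-1}\Delta\ge0$. For (c), let $M'$ be general in $Z_{e_jb}$. Then $M'\oplus S_j\in Z_b$. Ranks are lower semicontinuous, so $\dim I_wM\ge\dim I_w(M'\oplus S_j)\ge\dim I_wM'$.

The general case follows by folding, see \cite[14.1]{lus} and \cite[\S5]{k96}. There is a symmetric affine Cartan matrix $(a_{kl})$ with a diagram automorphism whose orbits $O_0,\dots,O_r$ contain no adjacent vertices and satisfy $\ta_i(\alpha_j)=\sum_{l\in O_j}a_{kl}$ for $k\in O_i$. Replace $\alpha_i,\Lambda_i$ by sums over $O_i$, and $s_i,e_i,f_i$ by products over $O_i$. This sends reduced words to reduced words. It embeds $B(\infty)$ in the fixed points of its symmetric analogue and turns $\varepsilon_i$ into $\varepsilon_k$, $k\in O_i$. An element lies in $B(\lambda)$ if and only if its image lies in the corresponding highest weight crystal. So, by (K1), $\varepsilon_i^*$ is turned into $\varepsilon_k^*$. The three statements are therefore inherited from the symmetric case.
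\end{proof}

For $N\in\N$ and $x\ge0$, let $\Gamma(N,x)$ be the set of the elements $f_{j_1}^{a_1}\cdots f_{j_N}^{a_N}b'$ of $B(\infty)$, where the $j_k$ and the $a_k\geq 0$ are arbitrary and $\max_l\varepsilon_l^*(b')\le x$.

\begin{coro}\label{sweep}
If $b\in\Gamma(N,x)$ and $\bi$ has $N$ sweeps, then $\varepsilon_l^*(e_\bi^{\max}b)\le x$ for all $l$.
\end{coro}

\begin{proof}
The word $\bj=(j_1,\dots,j_N)$ is a subword of $\bi$, so by (a) we may take $\bi=\bj$. Let $b_1=f_{j_2}^{a_2}\cdots f_{j_N}^{a_N}b'$. Then $e_\bj^{\max}b=e_\bj^{\max}b_1$. By (a) we may now delete the letter $j_1$, and we conclude by induction on $N$.
\end{proof}

\section{Approximation by random Littelmann paths}\label{approx}

\subsection{The random paths and their limits}
From now on $m$ tends to infinity through powers of $2$, and the parameters $s,T,\kappa$ are dyadic. Give each path $\eta$ in the crystal of $\pi_{\Lambda_0}$ a probability proportional to $e^{(\hat\mu|\wt\eta)/m}$. Let $X$ be the concatenation of independent paths with this law, parametrized by the level. Let $Y$ be the path whose restriction to $[0,n]$, for each integer $n$, is the dominant path in the crystal of $X|_{[0,n]}$. Put $b_n=b(X|_{[0,n]})$ and
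$$H(\lambda)=h_\mu\big((\lambda+\hat\rho)/m\big),\qquad \G(b)=H(0)\,e^{(\hat\mu|\wt b)/m}.$$
By the Weyl--Kac formula, $\G$ is a probability on $B(\infty)$ and $\G(B(\lambda))=H(\lambda)$. It is invariant under $b\mapsto b^*$. Summing over the crystal of a dominant path $\zeta$ gives, as in \cite{llp},
\begin{equation}\label{doob}
\P(Y|_{[0,n]}=\zeta)=\P(X|_{[0,n]}=\zeta)\,H(\zeta(n))/H(0).
\end{equation}
Given $Y|_{[0,n]}$, the law of $b_n$ is $\G$ conditioned on $B(Y(n))$. In particular, for $S\subset B(\infty)$,
\begin{equation}\label{tv}
|\P(b_n\in S)-\G(S)|\le1-\E H(Y(n)).
\end{equation}
Let $X^m(t)=X(mt)/m$ and $Y^m(t)=Y(mt)/m$, viewed in $V$.

\begin{prop}\label{conv}
In distribution, for the uniform norm, $X^m$ tends to $B^{(\mu)}$ on $[0,T]$, and $Y^m$ tends to $A$ on $[s,T]$ when $0<s<T$.
\end{prop}

\begin{proof}
Let $\nu$ be the $E$-component of $X(1)$. One has $2(\hat\mu|X(1))=(X(1)|X(1))-|\nu-\mu|^2$. Weight multiplicities are invariant under the translations of $W$. So, given its class modulo the coroot lattice, $\nu$ has probabilities proportional to $e^{-|\nu-\mu|^2/2m}$. By the Poisson formula there is a $c>0$ such that, uniformly in $z\in E$,
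\begin{equation}\label{laplace}
\E e^{\langle z,\nu\rangle}=e^{\langle z,\mu\rangle+m|z|^2/2}\big(1+O(e^{-cm})\big).
\end{equation}
The invariance principle follows for the walk $X(n)$, $n\in\N$.

It remains to control the path between integer times. Along an $i$-string the probabilities decrease from the top. So a string of length $n$ gives at least a quarter of its mass to elements with $\ta_i(\wt)\ge n/2$. Hence
$$\P\big(\varepsilon_i(X|_{[0,1]})\ge x\big)\le4\,\P\big(\ta_i(X(1))\ge x/2\big),$$
which is $o(1/m)$ for $x=m^{3/4}$ by (\ref{laplace}). A point of $V$ with level in $[0,1]$ and all $\ta_i\ge-x$ has norm $O(1+x)$. This proves the first assertion.

Let $n=ms$, and write $(Y(n)+\hat\rho)/m=(t_m,t_my_m)$ in $V$, so that $t_m\to s$. Let $\mu'\in\Al$. By (\ref{laplace}), the normalizing constants of the laws of one step for $\mu'$ and $\mu$ have the ratio $1+O(e^{-cm})$. By (\ref{heat}) and (\ref{defh}), for $v=(t,ty)$, $e^{(\hat\mu|v)}h_\mu(v)$ is $D(\mu)k_{1/t}(\mu,y)$ times a factor independent of $\mu$. So, by (\ref{doob}), the density of the law of $Y|_{[0,n]}$ for $\mu'$ with respect to its law for $\mu$ is
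$$(1+o(1))\,\frac{k_{1/t_m}(\mu',y_m)}{k_{1/t_m}(\mu,y_m)}\,\frac{k_{m/g}(\mu,\rho/g)}{k_{m/g}(\mu',\rho/g)},$$
where the $o(1)$ is deterministic. The last ratio tends to $1$. Thus any limit point $\sigma$ of the laws of $y_m$ on $\bar\Al$ satisfies
$$\int k_{1/s}(\mu',y)\,k_{1/s}(\mu,y)^{-1}\sigma(dy)=1\qquad\text{for all }\mu'\in\Al .$$
Integrating in $\mu'$ against the characters gives $\sigma=k_{1/s}(\mu,\cdot)\varpi$. Hence $Y^m(s)$ tends in distribution to $A(s)$, which lies in the open cone $C$.

Finally, by (\ref{doob}), given $Y^m(s)=v_m$, the law of $Y^m(s+\cdot)$ on $[0,T-s]$ is that of $v_m+X^m$ weighted by
$$1_{\{v_m+X^m\text{ stays in }\bar C\}}\ \frac{h_\mu(v_m+X^m(T-s)+\hat\rho/m)}{h_\mu(v_m+\hat\rho/m)}.$$
Let $v_m\to v\in C$. The function $h_\mu$ is bounded and continuous at positive levels, and the indicator is almost surely continuous at $v+B^{(\mu)}$. So this law tends to that of $v+B^{(\mu)}$ conditioned to stay in $C$ forever.
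\end{proof}

\subsection{The main estimate}
The point of the next statement is that $N$ does not depend on $m$.

\begin{prop}\label{key}
For every $\gamma>0$ there is an $N$ such that $\G(\Gamma(N,\gamma m))\ge1-\gamma$ for all large $m$.
\end{prop}

\begin{proof}
We use Proposition \ref{conv} to choose successively $s,T,\kappa,p$. All the bounds below hold for $m$ large enough.

(1) Choose $s$ so small that $\max_i\varepsilon_i(b_{ms})\le\gamma m$ with probability at least $1-\gamma/4$. This is possible since $\varepsilon_i(b_{ms})=-m\min_{[0,s]}\ta_i(X^m)$.

(2) By (\ref{inside}), choose $T>s$ such that $\E H(Y(mT))\ge1-\gamma/4$.

(3) Let $\lambda=Y(ms)$ and $\lambda'=\lambda-\kappa m\hat\rho$. The event that $\lambda'$ is dominant and $b_{ms}\in B(\lambda')$ has the probability $\E[1_{\{\lambda'\text{ dominant}\}}H(\lambda')/H(\lambda)]$. For small $\kappa$ this tends to $\E[h_\mu(A(s)-\kappa\hat\rho)/h_\mu(A(s))]$, which tends to $1$ as $\kappa\to0$. Choose $\kappa$ such that the event has probability at least $1-\gamma/4$.

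(4) Cut the increments of $X$ on $[ms,mT]$ into $p$ paths $\zeta_1,\dots,\zeta_p$ of equal duration. Choose $p$, a power of $2$, so large that $\max_{i,l}\varepsilon_i(\zeta_l)\le\kappa m/2$ with probability at least $1-\gamma/4$.

Let $N$ be given by Lemma \ref{finite}. Suppose that the events of (1), (3) and (4) occur. Let $\eta$ be a Littelmann path of highest weight $\lambda'$ with $b(\eta)=b_{ms}$. The paths $\eta*\pi_{\kappa m\hat\rho}$ and $X|_{[0,ms]}$ have the same highest weight and the same image in $B(\infty)$. So they correspond under an isomorphism of crystals, and
$$b_{mT}=b\big(\eta*(\pi_{\kappa m\hat\rho}*\zeta_1*\cdots*\zeta_p)\big).$$
By Lemmas \ref{finite} and \ref{concat}, $b_{mT}=f_{j_1}^{*a_1}\cdots f_{j_N}^{*a_N}b_{ms}$. Since $\varepsilon_i^*(b_{ms}^*)=\varepsilon_i(b_{ms})\le\gamma m$, this shows that $b_{mT}^*\in\Gamma(N,\gamma m)$. We conclude by (2), (\ref{tv}) and the invariance of $\G$ under the involution.
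\end{proof}

\section{The highest weight process}\label{hwp}

\begin{lemm}\label{freeze}
Suppose that $b_n\in\Gamma(N,x)$, and that $\ta_i(Y(t))>x$ for all $i$ and all $t\in[n_0,n]$. Then $\PP_\bi X-Y$ is constant on $[n_0,n]$ for every word $\bi$ with $N$ sweeps.
\end{lemm}

\begin{proof}
We work on $[0,n]$. Further Pitman transforms lead from $\eta_0=\PP_\bi X$ through paths $\eta_1,\eta_2,\dots$ to $\eta_l=Y$. By Corollary \ref{sweep} and (\ref{slack}),
\begin{equation}\label{phi}
\varphi_i(\eta_k)\ge\ta_i(Y(n))-x\qquad\text{for all }i,k .
\end{equation}
We show by descending induction that $\eta_k-Y$ is constant on $[n_0,n]$. Suppose that this holds for $\eta_{k+1}=\PP_i\eta_k=\eta_k+\xi\alpha_i$, where $\xi(t)=-\min_{[0,t]}\ta_i(\eta_k)$. If $\xi$ is not constant on $[n_0,n]$, then $\ta_i(\eta_k)$ attains its minimum on $[0,n]$ at some $t\in[n_0,n]$. As $\xi$ is constant on $[t,n]$,
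$$\varphi_i(\eta_k)=\ta_i(\eta_k(n)-\eta_k(t))=\ta_i(Y(n)-Y(t))<\ta_i(Y(n))-x,$$
contrary to (\ref{phi}).
\end{proof}

\begin{theo}\label{hw}
There is a process $\Lambda$, adapted to $B$ and distributed as $A$, with the following property. Almost surely, for each $s>0$ there is an $N$ such that $\PP_\bi B^{(\mu)}-\Lambda$ is constant on $[s,\infty)$ for every word $\bi$ with $N$ sweeps.
\end{theo}

\begin{proof}
Let $\mathcal S(N,s,T)$ be the set of paths $\eta$ in $V$ such that the increments of $\PP_\bi\eta$ on $[s,T]$ are the same for all words $\bi$ with $N$ sweeps. This set is closed, since each $\PP_\bi$ is continuous.

Fix $s$ and $\gamma$, and take $N$ from Proposition \ref{key}. It does not depend on $T$. Consider the hypotheses of Lemma \ref{freeze} with $n_0=ms$, $n=mT$ and $x=\gamma m$. By (\ref{tv}) and Proposition \ref{conv}, the upper limit in $m$ of the probability that they fail is at most
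\begin{equation}\label{err}
o_\gamma+1-\E h_\mu(A(T)),\quad\text{where}\quad o_\gamma=\gamma+\P\big(\min_i\inf_{t\ge s}\ta_i(A(t))\le\gamma\big).
\end{equation}
By the portmanteau theorem, (\ref{err}) also bounds $\P(B^{(\mu)}\notin\mathcal S(N,s,T))$. Letting $T\to\infty$ and using (\ref{inside}), we get $\P(B^{(\mu)}\notin\mathcal S(N,s,\infty))\le o_\gamma$. Now $o_\gamma\to0$ as $\gamma\to0$. Hence almost surely, for all $s>0$, the function $t\mapsto\PP_\bi B^{(\mu)}(t)-\PP_\bi B^{(\mu)}(s)$ on $[s,\infty)$ does not depend on $\bi$ once $\bi$ has enough sweeps. Call it $J(s,t)$.

To find the law of $J$, keep $\gamma$ and $N$ as above and fix one word $\bi$ with $N$ sweeps. Under the hypotheses of Lemma \ref{freeze}, $\PP_\bi X^m$ and $Y^m$ have the same increments on $[s,T]$. These processes tend in distribution to $\PP_\bi B^{(\mu)}$ and $A$. Let $\Phi$ be a continuous functional, with values in $[0,1]$, of a path on a fixed compact interval starting at $s$. Letting $m$ and then $T$ tend to infinity, we obtain
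$$\big|\E\Phi(J(s,\cdot))-\E\Phi(A(\cdot)-A(s))\big|\le2o_\gamma .$$
So $J$ is distributed as the family of the increments of $A$. Since $A(s)\to0$ as $s\to0$, the limit
\begin{equation}\label{deflambda}
\Lambda(t)=\lim_{s\to0}J(s,t)
\end{equation}
exists almost surely, and it has the stated properties.
\end{proof}

\section{A uniform bound for the L\'evy transforms}\label{bound}

This section is deterministic. A \emph{space-time path} is a continuous path $\eta$ in $\hat V$, starting from $0$, which has level $t$ at time $t$. We put
$$\epsilon(t)=\max_j\sup_{s\le t}\big(-\ta_j(\eta(s))\big).$$
On $[0,t]$, $\eta$ is a uniform limit of rational piecewise linear space-time paths. A suitable multiple of such a path is a concatenation of integral segments of positive level, hence a Littelmann path. By homogeneity and continuity, Proposition \ref{ineq}(b) therefore holds with
$$\Delta=\PP_{w'}\eta(t)-\PP_w\eta(t),\qquad \epsilon=\epsilon(t).$$

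\begin{prop}\label{levy}
There is a constant $K$, depending only on $R$, such that for every space-time path $\eta$, every $t\ge0$ and all $w,i$ with $s_iw>w$,
$$0\le\ta_i(\LL_i\PP_w\eta(t))\le K(t+\epsilon(t)).$$
\end{prop}

\begin{proof}
Fix $t$. Write $\epsilon=\epsilon(t)$ and $Q_{w,i}=\ta_i(\LL_i\PP_w\eta(t))$, which is clearly non negative. The constants $K,K_1,K_2$ depend only on $R$, and $K$ may change from line to line. We shall read the $Q_{w,i}$ in the Laplacian of the function $F$ on $E$ defined by
$$F(y)=(w\hat y\,|\,\PP_w\eta(t))\qquad\text{for }y\in w^{-1}\bar\Al .$$

\emph{Step 1: the Laplacian of $F$.} For $s_iw>w$, the definition of $\PP_i$ gives
\begin{equation}\label{edge}
(s_iw)^{-1}\PP_{s_iw}\eta(t)=w^{-1}\PP_w\eta(t)-Q_{w,i}\,w^{-1}\alpha_i .
\end{equation}
The affine function $y\mapsto(\hat y|w^{-1}\alpha_i)$ is positive on $w^{-1}\Al$ and negative on $(s_iw)^{-1}\Al$. So $F$ is well defined and continuous. The function $F(y)+t|y|^2/2$ is affine on each alcove, and its normal derivative increases by $|\alpha_i|Q_{w,i}$ across the common face of these two alcoves. If $\sigma_{w,i}$ is the surface measure of that face, then, as distributions,
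\begin{equation}\label{lap}
\nabla^2F=\sum_{s_iw>w}|\alpha_i|\,Q_{w,i}\,\sigma_{w,i}-rt .
\end{equation}

\emph{Step 2: first differences.} Let $y\in w^{-1}\Al$, and let $y'\in w'^{-1}\Al$ be its mirror image in a wall (any reflecting hyperplane of $W$) which does not separate $y$ from $\Al$. Then $w<w'$ and $w'y'=wy$. So $F(y')-F(y)=(w\hat y|\Delta)$, and Proposition \ref{ineq}(b) gives
$$0\le F(y')-F(y)\le\epsilon\,(\hat y-\hat y'|\hat\rho)=\epsilon\big(\langle y-y',\rho\rangle+\tfrac g2(|y'|^2-|y|^2)\big).$$
Let $\beta\in R$. One goes from $y$ to $y+\beta^\vee$ by reflecting in the walls $\langle\beta,\cdot\rangle=k$ and $\langle\beta,\cdot\rangle=k+1$, where $k=\lceil\langle\beta,y\rangle\rceil$. Hence the function $G_\beta(y)=F(y+\beta^\vee)-F(y)$ satisfies
\begin{equation}\label{first}
|G_\beta(y)|\le K\epsilon\,(1+|\langle\beta,y\rangle|).
\end{equation}
When $\langle\beta,y\rangle>0$, both reflections move away from $\Al$. In that case, on the alcove $w^{-1}\Al$ of $y$,
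\begin{equation}\label{affine}
G_\beta(y)=(w\hat y|\Delta),\quad\text{with }\Delta=\PP_{w''}\eta(t)-\PP_w\eta(t)\text{ for some }w''>w .
\end{equation}
Since $\Delta$ has level $0$, the right-hand side is an affine function of $y$.

\emph{Step 3: a test function.} Fix $w_0,i$ with $s_iw_0>w_0$, and a point $y_0\in w_0^{-1}\Al$. Let $\beta_1,\dots,\beta_r$ be the basis of $R$ which is positive on $y_0$. Let $(\omega_j)$ be the basis of $E$ dual to $(\beta_j^\vee)$, so that $\nabla^2=\sum_j\partial_{\omega_j}\partial_{\beta_j^\vee}$. Let $\nu_j$ be the uniform probability on the segment $[0,\beta_j^\vee]$.

Let $\chi$ be the translate to $y_0$ of a fixed smooth non negative function with compact support, equal to $1$ on a large ball. We take this ball so large that $\psi=\chi*\nu_1*\cdots*\nu_r$ equals $1$ on $w_0^{-1}\bar\Al$. Let $\psi_j$ be the same convolution without $\nu_j$. Its support lies within a distance $K_1$ of $y_0$. By (\ref{lap}),
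\begin{equation}\label{test}
K^{-1}Q_{w_0,i}-Kt\le\int\psi\,\nabla^2F=\sum_{j=1}^r\int\psi_j(y)\,\partial_{\omega_j}G_{\beta_j}(y)\,dy .
\end{equation}
It remains to bound each term of this sum from above by $K\epsilon$.

\emph{Step 4: second differences.} Let $z=\langle\beta_j,y_0\rangle$, and let $K_2$ be large compared with $K_1$. If $z\le K_2$, we integrate by parts and use (\ref{first}).

Suppose that $z>K_2$. Let $y\in w^{-1}\Al$ be in the support of $\psi_j$. Choose $y'=y-a\omega_j$, lying in some open alcove $u^{-1}\Al$, with $z/3\le a\langle\beta_j,\omega_j\rangle\le z/2$. A root $\alpha$ with $\langle\alpha,\omega_j\rangle>0$ is a sum of $\beta_l$'s in which $\beta_j$ occurs. Hence $\langle\alpha,y_0-a\omega_j\rangle\ge z/2$, and
$$\langle\alpha,y\rangle>\langle\alpha,y'\rangle>1 .$$
A root orthogonal to $\omega_j$ has the same value at $y$ and $y'$. All roots are less than $1$ on $\Al$. So every wall which separates $\Al$ from $y'$ also separates $\Al$ from $y$. This means that $w=vu$ with $\ell(w)=\ell(v)+\ell(u)$.

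By Proposition \ref{ineq}(b), the value at $y'$ of the affine function in (\ref{affine}) is $(u\hat y'|v^{-1}\Delta)\ge0$. In other words,
$$a\,\partial_{\omega_j}G_{\beta_j}(y)\le G_{\beta_j}(y).$$
The right-hand side is at most $K\epsilon z$ by (\ref{first}), and $a\ge z/K$. Thus $\partial_{\omega_j}G_{\beta_j}\le K\epsilon$ almost everywhere on the support of $\psi_j$. In view of (\ref{test}), this finishes the proof.
\end{proof}

\section{The representation theorems}\label{rep}

\subsection{Representation in a general alcove}
We now allow $\mu\in\bar\Al$.

\begin{theo}\label{main}
For $\mu\in\bar\Al$, formula (\ref{deflambda}) defines an adapted process $\Lambda$ distributed as $\{(t,tZ^\mu_{1/t}),\ t\ge0\}$. Almost surely, for all $0<s<T$, there is an $N$ such that $\PP_\bi B^{(\mu)}-\Lambda$ is constant on $[s,T]$ for every word $\bi$ with $N$ sweeps. Almost surely, for all $i$ and $T$,
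$$\lim_{\ell(w)\to\infty,\ s_iw>w}\ \sup_{0\le t\le T}\big|\ta_i\big(\LL_i\PP_wB^{(\mu)}(t)-\Lambda(t)\big)\big|=0 .$$
\end{theo}

\begin{proof}
For $\mu\in\Al$ the first two assertions are in Theorem \ref{hw}. By the Cameron--Martin formula, the laws of the $B^{(\mu)}$ on $[0,T]$ are equivalent, and they are continuous in $\mu$ for the total variation norm. The restriction of $\Lambda$ to $[0,T]$ is a function of that of $B^{(\mu)}$, and this function does not depend on $\mu$. The finite dimensional distributions of $Z^\mu$ are continuous in $\mu\in\bar\Al$. So these two assertions extend to the boundary.

Let $d_w=\ta_i(\LL_i\PP_wB^{(\mu)}-\Lambda)$, and fix $s>0$. By Proposition \ref{levy}, and since $\Lambda$ stays in $\bar C$, we have $|d_w|\le K(s+\epsilon(s))$ on $[0,s]$ whenever $s_iw>w$. Since $\LL_i\PP_w$ is the mean of $\PP_w$ and $\PP_{s_iw}$, the function $d_w$ is constant on $[s,T]$ when $\ell(w)$ is large. The same bound then holds on $[0,T]$. It tends to $0$ with $s$, by the continuity of $B$.
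\end{proof}

For an infinite reduced word $(i_k)$, the string parameters $\xi_k(t)$ are defined by
$$\PP_{i_k}\cdots\PP_{i_1}B^{(\mu)}(t)=B^{(\mu)}(t)+\sum_{l=1}^k\xi_l(t)\alpha_{i_l}.$$
When $\mu\in\Al$, each $\xi_k$ is constant for large $t$, because all the $\ta_i(B^{(\mu)}(t))$ tend to $+\infty$. By Theorem \ref{hw}, $\omega(B)=\lim_{t\to\infty}(\Lambda(t)-B^{(\mu)}(t))$ exists. Theorems \ref{hw} and \ref{main} then give, almost surely,
\begin{equation}\label{assump}
\lim_{k\to\infty}\ta_{i_k}\Big(\omega(B)-\sum_{l<k}\xi_l(\infty)\alpha_{i_l}-\frac12\xi_k(\infty)\alpha_{i_k}\Big)=0 .
\end{equation}
This is the first assumption of the section ``What we hope'' of \cite{def2}.

\subsection{Representation of the eigenvalues of the Brownian motion on $SU(n)$}
Let $E=\{x\in\R^n;\ \sum x_j=0\}$, $n\ge2$, and let $u_j$ be the projection on $E$ of the $j$-th basis vector. Indices are read modulo $n$, and $\alpha_j=u_j-u_{j+1}$. Let $\eta_k=\PP_k\cdots\PP_2\PP_1B^{(\mu)}$, so that $\eta_k=\eta_{k-1}+\xi_k\alpha_k$.

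\begin{theo}\label{typeA}
Almost surely, uniformly on compact subsets of $[0,\infty)$,
$$\lim_{k\to\infty}(\eta_k+\xi_ku_{k+1})=\lim_{k\to\infty}\frac1n\sum_{l=1}^n\eta_{k+l}=\Lambda .$$
\end{theo}

\begin{proof}
View $w_k=s_k\cdots s_1$, which is reduced, as a periodic permutation of $\Z$. It sends $1$ to $k+1$, and it is increasing on the integers not congruent to $1$. So for $j\not\equiv k,k+1$, the root $w_k^{-1}\alpha_j$ is positive and has height at most $2$. Proposition \ref{ineq}(b), with $w=w_k$ and $w'=s_jw_k$, gives $-\inf_{[0,t]}\ta_j(\eta_k)\le2\epsilon(t)$. With Proposition \ref{levy} we obtain
$$|\ta_j(\eta_k(t))|\le K(t+\epsilon(t))\qquad(j\not\equiv k,k+1).$$
Let $y_k=\eta_k-\Lambda$, a path in $E$. As in the proof of Theorem \ref{main}, this bound shows that $\ta_j(y_k)=o(1)$ for these $j$, locally uniformly. Hence $y_k=c_ku_{k+1}+o(1)$ for some real functions $c_k$.

By Theorem \ref{main}, $\ta_k(y_k)=\xi_k+o(1)$ and $\ta_k(y_{k-1})=-\xi_k+o(1)$. Thus both $c_k$ and $c_{k-1}$ equal $-\xi_k+o(1)$. This gives the first limit and shows that $c_k-c_{k-1}\to0$. The second limit follows, since $u_1+\cdots+u_n=0$.
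\end{proof}

\subsection{The correction cannot be omitted}

\begin{prop}\label{diverge}
Let $\mu\in\bar\Al$ and let $(i_k)$ be an infinite reduced word. Almost surely, for all $t>0$, $\xi_k(t)$ does not tend to $0$. So $\PP_{i_k}\cdots\PP_{i_1}B^{(\mu)}(t)$ has no limit.
\end{prop}

\begin{proof}
By the Cameron--Martin formula we may take $\mu\in\Al$. By Theorem \ref{hw}, $\xi_k(t)=\xi_k(\infty)$ for large $k$, so it is enough to consider $t=\infty$.

We use the co-Pitman transforms of \cite{bbo}. For $t\le T\le\infty$, let
$$\mathcal E_j^T\eta(t)=\eta(t)-\Big(\inf_{[t,T]}\ta_j(\eta)-\inf_{[0,T]}\ta_j(\eta)\Big)\alpha_j .$$
For finite $T$, this is $f_j^{\max}$ on Littelmann paths. Proposition \ref{ineq}(c), extended to space-time paths as in Section \ref{bound}, gives $\PP_w\eta(T)\ge\PP_w\mathcal E^T_j\eta(T)$. Also $\mathcal E_j^T\eta(T)=s_j(\eta(T)+n\alpha_j)$, where $n=-\inf_{[0,T]}\ta_j(\eta)$. Finally, summing (\ref{edge}) along a reduced word gives $\PP_w\eta(T)\ge w\eta(T)$, because $w$ sends the roots which occur to negative roots.

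Fix $k$. Write $w=s_{i_k}\cdots s_{i_1}$ as $s_{j_1}\cdots s_{j_k}$, with $j_l=i_{k+1-l}$, and let $\beta_l=s_{j_1}\cdots s_{j_{l-1}}\alpha_{j_l}>0$. Put $\zeta_0^T=B^{(\mu)}$, $\zeta_l^T=\mathcal E^T_{j_l}\zeta^T_{l-1}$ and $n_l^T=-\inf_{[0,T]}\ta_{j_l}(\zeta^T_{l-1})$. For finite $T$ the three facts above give, in $\hat V$,
\begin{equation}\label{lower}
\PP_wB^{(\mu)}(T)\ge\PP_w\zeta_k^T(T)\ge w\zeta_k^T(T)=B^{(\mu)}(T)+\sum_{l=1}^kn_l^T\beta_l .
\end{equation}

By Rogers and Pitman \cite{rp}, $\mathcal E_j^\infty$ maps a space-time Brownian motion in $V$ with drift $v$, where $\ta_j(v)>0$, to one with drift $s_jv$. So $\zeta_{l-1}^\infty$ has the drift $s_{j_{l-1}}\cdots s_{j_1}\hat\mu$, and $U_l=(\hat\mu|\beta_l)\,n_l^\infty$ is exponential with parameter $1$.

Since $\ta_{j_l}(\zeta^\infty_{l-1}(t))/t$ has a positive limit, an induction on $l$ shows that, as $T\to\infty$, $\zeta_l^T$ and $\zeta_l^\infty$ agree on $[0,T-o(T)]$ and differ by $o(T)$ on $[0,T]$. Hence $n_l^T=n_l^\infty$ for large $T$. Pairing (\ref{lower}) with $\hat\mu$ now gives
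$$\xi_1(\infty)+\cdots+\xi_k(\infty)\ge U_1+\cdots+U_k .$$
Let $c>0$. If the left-hand side is at most $ck$, then at least half of the $U_l$ are at most $2c$. By Markov's inequality this has probability at most $4c$, whatever $k$ is. So $\P(\xi_k(\infty)\to0)\le4c$ for every $c>0$.
\end{proof}

\end{document}
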